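# On the hardness of unknot diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct diagrams of the unknot with $n$ crossings that cannot be simplified by Reidemeister moves without first gaining at least $\sqrt n/41-3/2$ crossings. This proves the conjecture that the number of extra crossings needed to undo an unknot is unbounded. It follows that no finite set of local moves simplifies all unknot diagrams monotonically. The diagrams are cables built from a sum of four rational tangles, and the proof is combinatorial. We also obtain diagrams of split links that need a linear number of extra crossings.

## 1. Introduction

A *hard unknot* is a diagram of the trivial knot that cannot be turned into a circle by Reidemeister moves unless its number of crossings first goes up. Write $c(E)$ for the number of crossings of a diagram $E$. The *excess* of an unknot diagram $E$ is the least $x$ such that $E$ can be turned into a circle through diagrams with at most $c(E)+x$ crossings.

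Rational tangles are a natural source of hard unknots. Kauffman and Lambropoulou [KL1] gave combinatorial proofs of Conway's classification of these tangles, in which flypes play the leading role. A flype preserves the number of crossings, but carrying it out by Reidemeister moves may require new ones. In [KL2] they used the classification to produce infinitely many hard unknots, and they proposed the ratio $(c(E)+x)/c(E)$, the *recalcitrance*, as a measure of hardness.

The basic question is whether the excess can be large at all. Burton, Chang, Löffler, Maria, de Mesmay, Schleimer, Sedgwick and Spreer [B] showed by computer that three extra crossings can be necessary, and they recorded the conjecture that the excess is unbounded. Three is the largest lower bound that we know to have been established. We prove the conjecture.

**Theorem 1.** *For every $k\ge 1$ there is a diagram $U_k$ of the unknot with $n=416k^2$ crossings and the following property. Every sequence of Reidemeister moves from $U_k$ to a diagram with fewer than $n$ crossings passes through a diagram with at least*
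$$n+\frac{k-3}{2}\ \ge\ n+\frac{\sqrt n}{41}-\frac32$$
*crossings.*

The closest earlier result is due to Lunel, de Mesmay and Spreer [LMS]. They found split link diagrams that need on the order of $\sqrt n$ extra crossings to become disconnected. Their links contain a nontrivial sublink whose crossings can never be removed, and we borrow the idea of such a fixed reserve of crossings. The unknot has no invariant that could guarantee a reserve, so we replace the invariant by a structure that persists while the excess is small.

Our diagrams consist of bundles of $k$ parallel strands. A few extra crossings can disturb only a few strands. An undisturbed strand cuts the others into short pieces, and the linking numbers of these pieces account for all $n$ crossings. Before each Reidemeister move we hand this role to an undisturbed strand that the move does not touch.

Section 2 builds the diagrams. Section 3 introduces the persistent structure and describes the undisturbed strands. Section 4 proves Theorem 1 and draws consequences for arbitrary links and for local moves. Section 5 raises the bound of [LMS] for split links from $\sqrt n$ to a linear function of $n$, and ends with a short history.

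All diagrams lie on $S^2$. Lower bounds on the sphere also hold in the plane.

## 2. The Construction of the Diagrams

A face of a diagram is a *square* if it has four sides, and *large* if it has at least five. A *clasp* is a bigon whose two crossings have the same sign.

**Definition 1.** A *long diagram* is a diagram of one arc that runs from the bottom of a rectangle to the top. It is *null* if its closure is the unknot and its writhe is zero. Its *$k$-cable* consists of $k$ copies drawn parallel in the plane, each crossing being replaced by a $k\times k$ grid of crossings of the same kind.

A null diagram represents the trivial long knot with zero framing. Its $k$-cable is therefore isotopic, relative to the boundary, to $k$ vertical segments.

**Definition 2.** Let $G$ be a long diagram. Place its $k$-cable in each of two disjoint rectangles in $S^2$. The rest of the sphere is an annulus with $2k$ endpoints on each boundary circle. Number these modulo $2k$, in the same direction around the annulus, so that the strands in each rectangle join $j$ to $-1-j$. Using disjoint arcs in the annulus, join each point $j$ of the first rectangle to the point $j+1$ of the second. The resulting diagram is $W_k(G)$.

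This pattern of arcs is the one in Schubert's normal form for rational knots [Sch].

**Lemma 1.** *If $G$ is null, then $W_k(G)$ is a diagram of the unknot with $2k^2c(G)$ crossings and writhe zero.*

*Proof.* Leave the first rectangle at $j$. We enter the second at $j+1$, leave it at $-2-j$, enter the first at $-3-j$, and leave it at $j+2$. So the curve closes up only after $k$ rounds, and there is one component. Straightening the two cables removes all crossings, so it is the unknot.

If the strands in one rectangle are traversed in the directions $\epsilon_1,\dots,\epsilon_k\in\{\pm1\}$, that rectangle contributes $(\sum\epsilon_i)^2$ times the writhe of $G$, which is zero. $\square$

In the notation of [KL1], $[m]$ is a horizontal twist, $1/[m]$ is a vertical twist, and $N$ is the numerator closure. We start from the following diagram, of the kind found by Goeritz [Go]:
$$D_0=N\Big([2]+\frac1{[5]}+[-2]+\frac1{[-4]}\Big).$$
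For a rational tangle $T$, flypes give $[a]+T+[b]\sim T+[a+b]$ [KL1, Remark 1]. Hence $D_0$ represents $N(1/[5]+1/[-4])$, which is the $(2,1)$ torus knot, that is, the unknot.

The diagram $D_0$ has 13 crossings. Its faces are nine clasps, two pentagons and four hexagons. Each is bounded by a simple closed curve, and no two clasps share an edge.

Cut $D_0$ open at its upper closing arc, and follow the resulting long diagram by a copy with all crossings switched. This gives a null diagram $G_1$ with 26 crossings. Put
$$D=W_2(G_1).$$
This is an unknot diagram with 208 crossings and writhe zero. Let $e$ be one of its four edges that pass through the annulus.

**Lemma 2.**

1. *Every face of $D$ is bounded by a simple closed curve and is a clasp, a square or large. No two clasps share a crossing.*
2. *From any edge of $D$ one can reach a large face through a row of squares, possibly empty, leaving each square by the side opposite to the one entered.*
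3. *The two faces along $e$ are large and meet only in $e$.*

*Proof.* The faces of $D$ are of three kinds.

- There are copies of the bounded faces of $G_1$. These are clasps or large.
- There are squares, which make up the lane between the two strands of a cable.
- There are four faces meeting the annulus. Each is bounded by two annulus edges, the edge closing a lane in one rectangle, and a whole flank of the cable in the other. These faces are large.

The four crossings of a $2\times2$ grid belong one each to the four regions around the original crossing. This gives (1) and (3).

For (2), an annulus edge already lies on a large face. An edge parallel to an edge of $G_1$ is separated by at most one square from each of the two regions beside that edge, and one of these is large. Any other edge crosses a lane, and we follow the lane to its end. $\square$

**Definition 3.** From now on, $G$ is the null diagram obtained by cutting $D$ open at a point of $e$. We put $U_k=W_k(G)$ and $n_k=416k^2$.

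By Lemma 1, $U_k$ is an unknot diagram with $n_k$ crossings. The preliminary doubling was made in order to separate the clasps.

## 3. Some Facts about Scaffolds

Fix $k$ and orient $G$. Let $\Gamma_0$ be the plane graph underlying $D$, with the interior of $e$ deleted. The two faces along $e$ merge into the *outer face*.

We regard each face of $\Gamma_0$ as a polygon whose sides are its edges, with one exception. In the outer face, the two edges meeting at an end of $e$ count together as one side, called a *gate*. By Lemma 2(3), the two gates are separated by at least two sides in either direction. Every face of $\Gamma_0$ is thus a bigon or has at least four sides.

A *parallel copy* is obtained by pushing $G$ slightly to its left or to its right. Each point where it crosses $\Gamma_0$ is close to a vertex, and is said to *belong to* that vertex. These points cut the copy into arcs. Two of them are *tails*, which lie in the outer face and end on the two gates. Each of the others *runs along* one side of a face, from the preceding side to the following one.

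**Definition 4.** A *frame* is the image of $\Gamma_0$ under an orientation-preserving homeomorphism of $S^2$. An arc *follows* a frame if it begins and ends on the frame and meets the same edges, in the same order and directions, as a parallel copy with its tails removed.

We carry over to such an arc the orientation of $G$ and the expressions "belongs to" and "runs along". Inside a face the arc is unrestricted, and it may cross itself.

**Definition 5.** A *scaffold* for a link diagram $E$ is a pair of disjoint frames in general position with respect to $E$, each lying in the outer face of the other, such that:

1. One component of $E$ is divided into $2k$ *strands* alternating with $2k$ *connectors*.
2. The strands follow the first and the second frame in turn.
3. There are no intersections of $E$ with the frames other than those required by (2).

So each frame has $k$ strands, and each connector joins a gate of one frame to a gate of the other. A strand $S$ together with its two connectors is an *extended strand* $\widehat S$, oriented like $S$.

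The frames cut the distinguished component into *pieces*, among which are the connectors. Every other component of $E$ also counts as a piece.

Two pieces are *partners* for a frame $\Gamma$ in either of two cases:

- They are pieces of strands of $\Gamma$ that run along consecutive sides of one face.
- One is a connector, and the other runs along the gate of $\Gamma$ on which that connector ends.

Equivalently, the corresponding arcs of parallel copies cross. Since no face is a triangle, we have:

$(*)$ *Two pieces that lie in the same face and end on the same side of it are not partners.*

A *site* $\tau$ is either the pair of crossings of a clasp of $D$, or a single crossing of $D$ lying on no clasp. By Lemma 2(1), the sites partition the 208 crossings. Two branches of $G$ pass through each site. We call one of them first and the other second.

Let $S,S'$ be strands of the same frame, possibly equal, and take the corresponding parallel copies. Near $\tau$, the first branch of the copy for $S$ meets the second branch of the copy for $S'$ in $|\tau|$ points. The pairs of partners corresponding to these points are said to have *type* $(S,S',\tau)$, and so are the crossings of $E$ between them.

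Every pair of partners has exactly one type. If $|\tau|=1$, there is one pair of the given type. If $|\tau|=2$, there is either one pair, lying in the bigon, or two pairs, neither lying in a bigon.

**Definition 6.** A scaffold is *admissible* if, for every type $(S,S',\tau)$, the signs of the crossings of that type add up to the sum of the signs of $\tau$ in $D$. Signs are computed with the orientations of $\widehat S$ and $\widehat S'$.

A strand $C$ is *clean* if every crossing on $\widehat C$ is between partners for one of the frames, and every type $(C,S,\tau)$ or $(S,C,\tau)$ has exactly $|\tau|$ crossings.

**Lemma 3.** *If $E$ has an admissible scaffold, then $c(E)=n_k+x$ with $x\ge0$. Each frame has at most $2x$ strands that are not clean.*

*Proof.* The required sum of signs is $\pm|\tau|$, so each type has at least $|\tau|$ crossings. These numbers add up to $2\cdot k^2\cdot208=n_k$.

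Thus $x$ is the number of crossings between non-partners plus the total surplus of all types. Each such crossing, and each type with a surplus, spoils at most two strands of a given frame. $\square$

For the rest of this section, $(\Gamma,\Gamma^*)$ is an admissible scaffold and $C$ is a clean strand of $\Gamma$.

For any strand of $\Gamma$, join the far ends of its connectors by a simple path in $\Gamma^*$. The connectors and this path form its *closing arc*, which crosses the outer face of $\Gamma$ from gate to gate. The added path meets no strand of $\Gamma$. By cleanness, the pieces and the closing arc of $C$ are simple arcs.

We shall use repeatedly that two paths in a disc whose ends alternate on the boundary cross an odd number of times.

**Lemma 4.** *Let $S$ be a strand of $\Gamma$, possibly $C$, and let $g$ be an edge of $\Gamma$ with ends $u,v$. Suppose one of $C,S$ meets $g$ at a point belonging to $u$, and the other at a point belonging to $v$. Then the first point lies between $u$ and the second.*

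*Proof.* By Lemma 2(2), a row of squares leads from $g$ to a face $F$ that is large or outer. The two strands pass through each square along opposite sides. Their pieces there are not partners, so they are disjoint. Hence the points are in the asserted order on one edge of the row exactly when they are on the next. We may therefore assume that $g$ lies on $F$.

Take the two pieces that leave $g$ into $F$. If one is a connector, replace it by its closing arc. The other then runs along a side next to a gate, so it is a partner of neither connector. By this and $(*)$, the two arcs are disjoint.

Their far ends lie on different sides of $F$, because $F$ has at least five sides and the gates are separated by at least two. So these ends are in the same cyclic order as for parallel copies. If the points on $g$ were in the wrong order, the four ends would alternate and the arcs would cross. $\square$

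**Lemma 5.** *After a homeomorphism of $S^2$ preserving every vertex and edge of $\Gamma$, the extended strand $\widehat C$ is a parallel copy. Every other extended strand of $\Gamma$ crosses the same edges of $\Gamma\cup\widehat C$, in the same order, as a further parallel copy. That copy may lie on the other side of $\Gamma$, between $\Gamma$ and $\widehat C$, or beyond $\widehat C$.*

*Proof.* Let $S$ be a strand of $\Gamma$, possibly $C$. A piece of $\widehat C$ and a piece of $\widehat S$ can cross only if they are partners.

Partners outside a bigon have alternating ends. Here we replace a connector by its closing arc, the remainder of which misses the piece along the gate. So such partners cross an odd number of times. Since each type involving $C$ has exactly $|\tau|$ crossings, they cross exactly once, while partners in a bigon cross exactly twice.

*The position of $C$.* By Lemma 4 with $S=C$, the points of $C$ on each edge are ordered as for a parallel copy.

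In a face other than a bigon, the arcs of $C$, including the closing arc, are simple and cross pairwise at most once. The arcs that cross any given one are mutually disjoint, by $(*)$ and the separation of the gates. So the endpoints determine the order of the crossings along each arc, and hence the whole arrangement.

A bigon contains at most two arcs of $C$. If there are two, each has both ends on one side, and they cross twice. This arrangement is also unique. The first assertion follows.

*The points of $S$ on $\Gamma$.* Let $S\ne C$. If $S$ and $C$ follow $\Gamma$ on opposite sides, Lemma 4 determines the position of each point of $S\cap\Gamma$ relative to the points of $C$.

If they follow it on the same side, we must also compare corresponding points. Call a point of $S$ *near* if it lies between its vertex and the corresponding point of $C$. Corresponding pieces of $S$ and $C$ are disjoint. Therefore one end of a piece of $S$ is near exactly when the other is.

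This is immediate outside a bigon. In a bigon, the four ends $S_u,S_v,C_u,C_v$ lie on one edge $uv$. Ordering that edge from $u$ to $v$, Lemma 4 gives
$$C_u<C_v,\qquad S_u<C_v,\qquad C_u<S_v.$$
By disjointness, either $S_u<C_u<C_v<S_v$, or both ends of the piece of $S$ lie between $C_u$ and $C_v$.

So either all points of $S$ are near or none is. In every case $S$ meets $\Gamma$ in the same edges of $\Gamma\cup\widehat C$ as one of the three parallel copies.

*The course of $\widehat S$ inside a face.* Outside a bigon, the arcs of $C$ cross pairwise at most once. Each region they cut out is therefore determined by the side of each arc on which it lies. A piece of $\widehat S$ crosses certain mutually disjoint arcs of $C$ once each, and no others. Its starting point on $\Gamma$ thus determines the regions through which it passes.

In a bigon, a piece of $S$ avoids the arc of $C$ along its own side, and crosses the arc along the other side twice, whenever these arcs are present. Its two endpoints then determine its course. $\square$

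## 4. The Proof of the Main Theorem

The key step is that a frame can be moved next to any of its clean strands.

**Proposition 1.** *Let $(\Gamma,\Gamma^*)$ be an admissible scaffold for $E$, and let $C$ be a clean strand of $\Gamma$. Every neighbourhood of $\widehat C$ contains a frame $\Gamma'$ such that $(\Gamma',\Gamma^*)$ is an admissible scaffold for $E$.*

*Proof.* Push $\widehat C$ slightly to one side, and delete the parts before its first and after its last self-crossing. Call the result $\Gamma'$. By Lemma 5, $\Gamma'$ is a frame parallel to $\Gamma$. Every extended strand of $\Gamma$, including $\widehat C$, passes through $\Gamma\cup\Gamma'$ in the same way as a parallel copy.

The faces of $\Gamma\cup\Gamma'$ are of two kinds. There is one *wide* face for each face of $\Gamma_0$, lying in the corresponding face of both frames. The others are *thin* quadrilaterals between parallel edges, including the small squares at vertices.

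Let $O$ be the wide outer face. The frame $\Gamma^*$ misses $\Gamma\cup\Gamma'$ and contains the ends of $\widehat C$, so it lies in $O$. Also $\Gamma'$ lies in the outer face of $\Gamma^*$, since it meets $\Gamma$.

We check that the rest of $E$ misses $\Gamma'$. Let $q$ be a piece that is not part of an extended strand of $\Gamma$. If $q$ crosses $\widehat C$, then it is a partner of a connector of $C$, and it has its ends on $\Gamma^*$. It crosses neither $\Gamma$ nor the strand $C$. The only parts of the connectors that contribute to $\Gamma'$ are cut off from $\Gamma^*$ by pieces of $C$ running along gates. So $q$ cannot reach them.

Thus $(\Gamma',\Gamma^*)$ is a scaffold. The strands of $\Gamma'$ are the parts of the old extended strands between their first and last points on $\Gamma'$. To prove admissibility, we show that each type has the same crossings as before.

The strands of $\Gamma^*$ lie in $O$, and the connectors have not changed inside $O$. So the types for $\Gamma^*$ are unaffected.

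Now take a crossing between extended strands of $\Gamma$. It lies on two arcs in one face of $\Gamma\cup\Gamma'$. If this face is wide, each arc runs along corresponding sides for the two frames, or is part of a connector for both. So the crossing has the same type for both frames, or no type for either.

If the face is thin, each arc joins two opposite sides of the quadrilateral. There are two cases.

- The arcs join different pairs of sides. Then the corresponding parallel copies cross in this quadrilateral. The arcs therefore lie on partners for both frames, with the same type.
- The arcs join the same pair of sides. Then, for either frame, the pieces containing them run along the same side of a face or end on the same side. By $(*)$, they are partners for neither frame.

So all the sums in Definition 6 are unchanged. $\square$

**Proposition 2.** *Suppose that $E$ has an admissible scaffold and that $c(E)=n_k+x$ with $2x+4\le k$. Then every diagram obtained from $E$ by one Reidemeister move has an admissible scaffold.*

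*Proof.* The move takes place in a closed disc $B$ meeting $E$ in at most three arcs. Each of these passes through a crossing at most twice.

Between two extended strands of one frame lies a whole strand of the other, and admissibility forces more than two crossings on that strand. So each of the arcs meets at most one extended strand of a given frame.

By Lemma 3, the first frame has at least four clean strands. One of them, extended, misses $B$. Proposition 1 replaces the first frame by one that misses $B$. We then do the same for the second frame.

The move now takes place away from both frames. It does not change the way $E$ meets them, and it preserves the sum of the signs of the crossings between any two distinct pieces. So the scaffold remains admissible. $\square$

**Proof of Theorem 1.** In each rectangle of $U_k$, draw one more parallel copy of $G$ and delete the parts before its first and after its last self-crossing. These two frames form a scaffold. Each type has exactly $|\tau|$ crossings, with the signs they have in $D$, so the scaffold is admissible.

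By Lemma 3, a diagram with fewer than $n_k$ crossings has no admissible scaffold. A sequence of moves leading to such a diagram therefore contains a diagram $E$ that has an admissible scaffold while its successor has none. By Proposition 2, $2(c(E)-n_k)\ge k-3$. Finally, $k/2=\sqrt{n_k/1664}\ge\sqrt{n_k}/41$. $\square$

**Corollary 1.** *For every link and every $x$, the link has a diagram that cannot be brought to minimal crossing number without adding more than $x$ crossings.*

*Proof.* Take a diagram of the link with $c$ crossings, and form its connected sum with $U_k$ in a small disc on a connector. The result has $n_k+c$ crossings, and the scaffold is still admissible. For large $k$, a minimal diagram has fewer than $n_k$ crossings. The preceding proof shows that reaching it requires at least $(k-3)/2-c$ additional crossings. $\square$

A *local move* is a rule that replaces one specified tangle diagram in a disc by another, isotopic to it relative to the boundary.

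**Corollary 2.** *No finite set of local moves can undo every unknot diagram without increasing the number of crossings. The same holds if any fixed number of extra crossings is allowed.*

*Proof.* Each local move is realized by a fixed sequence of Reidemeister moves in its disc. Such a set would therefore bound the excess of all unknot diagrams. $\square$

**Remark 1.** The excess of $U_k$ is of order exactly $k$. In the 2-cable of $G$, the left strand can be isotoped, in the complement of the other, to a crossingless arc along the left side of the rectangle. Replace the stationary strand by $k-1$ parallel ones. This frees one strand of the $k$-cable using $O(k)$ extra crossings, and we repeat.

## 5. A Linear Bound for Split Links

For links, ordinary linking numbers supply the reserve of crossings, and we can do better. Unlike the examples in [LMS], ours have a growing number of components.

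**Theorem 2.** *For every $m\ge1$ there is a diagram of a split link with $n=64m+4$ crossings such that every sequence of Reidemeister moves making it disconnected passes through a diagram with at least $n+m-2$ crossings.*

*Proof.* *The diagram.* Delete one edge from $K_{3,3}$, call its ends *poles*, and subdivide each of the other eight edges once. Join $2m$ copies $J_1,\dots,J_{2m}$ of this planar graph in a chain, so that $J_i$ has poles $p_{i-1}$ and $p_i$. The resulting graph has $32m$ edges. Embed it in $S^2$ so that some circle $\gamma$, meeting it only at $p_m$, separates its two halves.

Replace each vertex by a ring, and clasp the rings of adjacent vertices. This uses $64m$ crossings. Adjacent rings have linking number $\pm1$, so they cross at least twice in every diagram. Let $A,X,B$ be the rings at $p_0,p_m,p_{2m}$.

Let $\delta$ be the arc of $\gamma$ outside the disc of $X$, prolonged slightly into that disc at both ends. Add a component $U$ bounding a thin neighbourhood of $\delta$. Let one long side of $U$ pass over $X$ twice, and the other pass under $X$ twice.

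The link is split. Indeed, we can swing the first side over half of the chain and the second side under it, leaving $U$ without crossings inside the disc of $X$.

*An unavoidable position.* Consider a sequence of moves ending in a disconnected diagram. The rings always form a connected set, so at the end $U$ misses $X$.

As long as the projection of $X\cup U$ misses that of $A\cup B$, we may puncture the sphere at a point of $A$ and a point of $B$. Then $X\cup U$ represents a fixed link in a thickened annulus.

The complement of $X$ there has a free fundamental group, generated by a meridian $\mu$ of $X$ and the core $t$ of the upper boundary. With suitable orientations, $U$ represents $\mu t\mu^{-1}t^{-1}$, which is not conjugate to a power of $t$. If $U$ had no crossings with $X$, it could be homotoped vertically into the upper boundary. So $U$ must cross $X$ throughout this period.

There is therefore a first diagram $E$ in which $X\cup U$ meets $A\cup B$. It arises from a second Reidemeister move creating two crossings, so $U$ still meets $X$. Say that $X\cup U$ meets $A$; the other case is the same.

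*The count.* Call two distinct components an *extra pair* if they cross in $E$ and are not adjacent rings. We claim that, for each $i\le m$, some extra pair either contains a non-pole ring of $J_i$ or consists of its two poles.

Suppose not. Then the six rings at the original vertices of $J_i$ are disjoint connected sets. The eight subdividing rings supply disjoint arcs joining them. The remaining components supply a ninth arc between the poles, by way of $A$ and $X\cup U$, which misses all the non-pole rings of $J_i$. This gives a planar graph with a $K_{3,3}$ minor, which is impossible. (This use of subdivision goes back to Sinden [Si].)

Each extra pair serves at most two values of $i$ and has at least two crossings. The pair $X,U$ serves none and has at least two more. Hence
$$c(E)\ge64m+m+2=n+m-2.\qquad\square$$

**History of hard unknots.** Goeritz [Go] gave a hard unknot in 1934. Doubled strands appear in the unknots of Freedman, He and Wang [FHW], and the families of [KL2] come from convergents of continued fractions. Hass and Nowik [HN] showed that a quadratic number of Reidemeister moves may be needed to undo an unknot.

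In the other direction, Hass and Lagarias [HL] gave an exponential bound on the number of moves. Dynnikov [Dy] proved that arc presentations of the unknot simplify monotonically, which yields a quadratic bound on the excess. Lackenby [La] obtained a polynomial number of moves through diagrams with at most $(7n)^2$ crossings.

The largest excess among unknot diagrams with at most $n$ crossings therefore has order between $\sqrt n$ and $n^2$. We do not know whether the linear bound of Theorem 2 holds for the unknot, or whether the recalcitrance is unbounded.
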